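# Rationality of quasi-lisse vertex operator superalgebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dong and Han proved that a vertex operator superalgebra $V$ is rational if its even part is. They conjectured that rationality of $V$, parity-twisted rationality of $V$, and rationality of the even part are equivalent. We prove this for simple quasi-lisse $V$ of strong CFT type, without assuming $C_2$-cofiniteness. The main step is to show that the associated variety of any quasi-lisse $V$ is the spectrum of the associated graded of its Zhu algebra. This also proves, for all quasi-lisse algebras, Zhu's conjecture that rationality implies $C_2$-cofiniteness.

## 1. Introduction

Let $V=V_{\bar0}\oplus V_{\bar1}$ be a vertex operator superalgebra (VOSA) over $\mathbb C$ as in [DH1]. Thus even vectors have weights in $\mathbb Z$ and odd vectors have weights in $\frac12+\mathbb Z$. Let $\sigma$ be the parity automorphism. We say that $V$ is of *strong CFT type* if $V_n=0$ for $n<0$, $V_0=\mathbb C\mathbf 1$ and $L(1)V_1=0$. Consider the conditions:

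- **(a)** $V$ is rational;
- **(b)** $V$ is $\sigma$-rational;
- **(c)** $V_{\bar0}$ is rational.

Dong and Han [DH1] proved (c)$\Rightarrow$(a) and conjectured that all three are equivalent.

Put $R_V=V/C_2(V)$. If $R_V$ is finitely generated, its reduced spectrum $X_V$ is a Poisson variety. If moreover $X_V$ has finitely many symplectic leaves, $V$ is called *quasi-lisse* [AK, HLi]. This class contains all $C_2$-cofinite VOSAs and many others, such as all admissible affine vertex operator algebras. For $g\in\{1,\sigma\}$ let $A_g(V)$ be the $g$-twisted Zhu algebra. Its associated graded algebra is a quotient of $R_V$.

### Previous results

- For simple $V$, condition (c) is equivalent to (a) and (b) together [DH2].
- For simple $C_2$-cofinite $V$ of strong CFT type, (a) implies (c). See [HM, Proposition 2.4] and [Mc2, Theorem 5.4], and the orbifold theorems [Mi2, CM]. The recent orbifold theorems for arbitrary finite groups [R, SY2] also need $C_2$-cofiniteness to conclude rationality.
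- Zhu [Z] conjectured that rationality implies $C_2$-cofiniteness. Sun and Yang [SY1] proved this for vertex operator algebras of CFT type that are generated by $V_1$ or strongly generated by $V_2$.
- Arakawa [A] conjectured that $\operatorname{Specm}\operatorname{gr}A_1(V)=X_V$ for simple finitely strongly generated $V$. This is known for admissible affine algebras [A, AEM] and for classically free algebras [SZ].

### New results

**Theorem 1.** *Let $V$ be a simple quasi-lisse VOSA of strong CFT type. Then (a), (b) and (c) are equivalent. Each of them implies that $V$ and $V_{\bar0}$ are $C_2$-cofinite.*

To my knowledge, (b)$\Rightarrow$(a) is new even for $C_2$-cofinite $V$. Theorem 1 also extends the structure theorems on strongly rational and strongly $\sigma$-rational algebras in [DH1, §§5–6], such as the reductivity of $V_1$. They hold under any one of (a), (b), (c), with "$C_2$-cofinite" weakened to "quasi-lisse".

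Call a point of $X_V$ *symplectic* if it is a smooth point at which the Poisson bivector is nondegenerate. Isolated points count as symplectic.

**Theorem 2.** *Let $V$ be any VOSA with $R_V$ finitely generated, and let $g\in\{1,\sigma\}$. Every symplectic point of $X_V$ lies in $\operatorname{Specm}\operatorname{gr}A_g(V)$. If $V$ is quasi-lisse, then*
$$\operatorname{Specm}\operatorname{gr}A_g(V)=X_V,$$
*and $A_g(V)$ is finite-dimensional if and only if $V$ is $C_2$-cofinite.*

Theorem 2 proves the conjectures of Arakawa and Zhu for quasi-lisse algebras. It needs no simplicity, self-duality or CFT-type assumption. I do not prove the three conjectures for arbitrary $V$.

To prove Theorem 2, we complete $V$ at a symplectic point and split the completion into a $\beta\gamma$-system and a graded $C_2$-cofinite algebra. This is a vertex analogue of the formal Darboux decompositions of Losev [Lo]. It is close in spirit to [GS] and to the free field realizations proposed in [BMR]. We then construct functionals on both factors. For the second factor we use Zhu's trace identities in the limit $q\to1$, in place of the modular transformation used in [DLM] to produce twisted modules.

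## 2. Zhu algebras in the additive coordinate

Write $Y(a,x)=\sum a_{(n)}x^{-n-1}$ and $\partial a=a_{(-2)}\mathbf 1$. Fix $g\in\{1,\sigma\}$. For $a$ of definite parity in any vertex superalgebra, put $\varepsilon(a)=-$ if $g=1$ and $a$ is odd, and $\varepsilon(a)=+$ otherwise.

Recall [Z, KW, DZ] that $A_g(V)=V/O_g(V)$, where $O_g(V)$ is spanned by
$$\operatorname{Res}_z\frac{(1+z)^{\operatorname{wt}a}}{z^2}Y(a,z)b\quad(\varepsilon(a)=+),\qquad \operatorname{Res}_z\frac{(1+z)^{\operatorname{wt}a-1/2}}{z}Y(a,z)b\quad(\varepsilon(a)=-).$$
Let $I$ be the span of the top-weight components of elements of $O_g(V)$. Then $I\supset C_2(V)$, the quotient $I/C_2(V)$ is an ideal of $R_V$, and $\operatorname{gr}A_g(V)=V/I$.

For any vertex superalgebra $W$, define
$$P_+(x)=\frac{\pi^2}{\sin^2\pi x},\qquad P_-(x)=\frac{\pi}{\sin\pi x},\qquad a\circ b=\operatorname{Res}_xP_{\varepsilon(a)}(x)Y(a,x)b.$$
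Let $O(W)$ be the span of all $a\circ b$. Call a linear functional on $W$ *periodic* if it vanishes on $O(W)$.

**Lemma 2.1.** *The top-weight components of elements of $O(V)$ span $I$.*

*Proof.* Put $Y[a,x]=Y(e^{xL(0)}a,e^x-1)$. Substituting $z=e^x-1$ turns the generators of $O_g(V)$ into
$$\operatorname{Res}_x\,(2\sinh(x/2))^{-k}\,Y[a,x]b,$$
with $k=2$ and $k=1$ respectively. The change-of-coordinate formula [Z, H] gives an operator $B=\exp\sum_{n>0}c_nL(n)$ with $BY(a,x)B^{-1}=Y[Ba,x]$. It uses only Virasoro commutators, so it holds for VOSAs.

Hence $O_g(V)$ is obtained from $O(V)$ by applying a power of $(2\pi i)^{L(0)}$, which rescales $x$, and then $B$. Both operations preserve top-weight components up to nonzero scalars. ∎

## 3. Existence of periodic functionals

A *graded* vertex superalgebra will mean $W=\bigoplus_{r\in\frac1M\mathbb Z}W_r$, for some $M\ge1$, such that:

- the $W_r$ are finite-dimensional sub-superspaces and vanish for $r\ll0$;
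- $\mathbf 1\in W_0$ and $(W_r)_{(n)}W_s\subset W_{r+s-n-1}$.

We assume no Virasoro action and no relation between degree and parity. "Homogeneous" refers to both degree and parity.

**Proposition 3.1.** *Let $W\ne0$ be graded and $C_2$-cofinite, with $\partial=\tau_{(0)}$ for some $\tau\in W$. Then $W$ has a nonzero periodic functional.*

*Proof.* Since $\partial=\tau_{(0)}$, homogeneous submodules of $W$ are ideals. Periodic functionals pull back from quotients, so we may assume that $W$ has no proper nonzero homogeneous submodule.

Let $H$ be the degree operator. Let $\kappa$ be the identity if $g=1$, and the parity operator if $g=\sigma$. For $v\in W_r$ put $o(v)=v_{(r-1)}$ if $r\in\mathbb Z$, and $o(v)=0$ otherwise. Define the formal series
$$T(v)=\operatorname{tr}_W\big(\kappa\,o(v)\,q^H\big)\in\mathbb C((q^{1/M})).$$

**Step 1: $T\neq0$.** If $g=1$, then $T(\mathbf 1)\neq0$. Suppose $g=\sigma$. Let $\mathcal A$ be the even degree-zero part of the algebra generated by the modes. The even part of $W_0$ is a simple $\mathcal A$-module, and the odd part is simple or zero.

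These two modules are not isomorphic. Suppose an isomorphism sends $\mathbf 1$ to an odd vector $c$. If $a_{(n)}c\ne0$ with $a$ homogeneous and $n\ge0$, then some operator $Ba_{(n)}\in\mathcal A$ fixes $c$. This is impossible, because that operator kills $\mathbf 1$. So $c_{(-1)}$ supercommutes with all modes, and in particular has square zero. Its kernel is a homogeneous submodule containing $c$ but not $\mathbf 1$, a contradiction.

By the density theorem, some element of $\mathcal A$ has nonzero supertrace on $W_0$. By associativity [LL, Proposition 4.5.7], it acts on the finite-dimensional space $W_0$ as some $o(v)$. Then $T(v)\ne0$.

**Step 2: trace identities.** Let $a\in W_r$ and $b\in W_s$ be homogeneous. For $n\in\mathbb Z$ put
$$\nu=n+1-r,\qquad \beta^\pm_n=\frac1{1\mp q^\nu}-[n\ge0],$$
where $[n\geq 0]$ is $1$ if $n\ge0$ and $0$ otherwise. For $j\ge0$ set
$$E_j^+=\sum_{n:\,\nu\ne0}\nu\binom nj\beta_n^+,\qquad E_j^-=-\sum_n\binom nj\beta_n^-.$$
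These are power series in $q^{1/M}$, convergent for $|q|<1$. Define
$$a\circ_qb=\begin{cases}a_{(-2)}b+r\,a_{(-1)}b+\sum_{j\ge0}E_j^+a_{(j)}b,&\varepsilon(a)=+,\\ a_{(-1)}b+\sum_{j\ge0}E_j^-a_{(j)}b,&\varepsilon(a)=-.\end{cases}$$
We claim that
$$T(a\circ_qb)=0.\tag{3.1}$$
This is trivial unless $r+s\in\mathbb Z$ and $a,b$ have the same parity. In that case put $b^n=b_{(r+s-2-n)}$. Cyclicity of the trace and the commutator formula give
$$(1\mp q^\nu)\operatorname{tr}(\kappa\, a_{(n)}b^nq^H)=\operatorname{tr}(\kappa\,[a_{(n)},b^n]\,q^H)=\sum_j\binom njT(a_{(j)}b),$$
where $\pm=\varepsilon(a)$ and the bracket is the supercommutator.

The normally ordered product is ${:}a_{(n)}b^n{:}=a_{(n)}b^n-[n\ge0]\,[a_{(n)},b^n]$. Its trace against $\kappa q^H$ is therefore $\beta_n^\pm\sum_j\binom njT(a_{(j)}b)$, except when $\nu=0$ and $\varepsilon(a)=+$. Now (3.1) follows from
$$o(a_{(-1)}b)=\sum_n{:}a_{(n)}b^n{:}\,,\qquad o(a_{(-2)}b+r\,a_{(-1)}b)=-\sum_n\nu\,{:}a_{(n)}b^n{:}\,,$$
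since the exceptional term has coefficient zero in the second sum.

**Step 3: the limit $q\to1$.** Put $q=e^{-\ell}$ and let $\ell\to0^+$. Replacing $[n\ge0]$ by $[\nu>0]$ changes $E_j^\pm$ by a constant. Riemann sums in $y=\ell\nu$ then give
$$\ell^{j+2}E_j^+\to\frac1{j!}\int_{\mathbb R}\frac{y^j|y|}{e^{|y|}-1}\,dy,\qquad \ell^{j+1}E_j^-\to\frac1{j!}\int_{\mathbb R}\frac{y^j\operatorname{sgn}y}{e^{|y|}+1}\,dy.$$
Multiply these limits by $x^j$ and sum over $j$, for $|x|<1$. Expanding the denominators in geometric series gives, respectively,
$$\sum_{m\ne0}\frac1{(x+m)^2}=P_+(x)-x^{-2},\qquad\sum_{m\ne0}\frac{(-1)^m}{x+m}=P_-(x)-x^{-1}.$$
Define the *level* $h$ of $(a,b)$ to be $r+s+1$ if $\varepsilon(a)=+$, and $r+s$ otherwise. We have shown that
$$\ell^{\,h-H}(a\circ_qb)\longrightarrow a\circ b.\tag{3.2}$$

**Step 4: conclusion.** Suppose $O(W)=W$. Choose $n_0$ with $W_r\subset C_2(W)$ for $r>n_0$. Choose $N\ge n_0$ such that $T$ is nonzero on $W_{\le N}$, and such that $W_{\le n_0}$ lies in the span of the $a\circ b$ of level at most $N$.

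Each homogeneous $a_{(-2)}b$ agrees, up to terms of lower degree, with $a\circ b$ or with $(\partial a)\circ b$. By induction on the degree, $W_{\le N}$ therefore has a basis $\{a^i\circ b^i\}$ with all levels at most $N$.

By (3.2), the determinant of the vectors $a^i\circ_qb^i$ is nonzero for real $q$ close to $1$. It is thus a nonzero power series in $q^{1/M}$. So these vectors form a basis of $W_{\le N}\otimes\mathbb C((q^{1/M}))$. By (3.1), $T$ vanishes on $W_{\le N}$, a contradiction. ∎

Let $\Pi$ be an invertible antisymmetric $m\times m$ matrix, with $m\geq0$. The *$\beta\gamma$-system* $S$ is freely generated by even vectors $y_1,\dots,y_m$ with $y_{i(n)}y_j=\delta_{n0}\Pi_{ij}\mathbf 1$ for $n\ge0$. We grade it by $\deg y_i=\frac12$.

**Proposition 3.2.** *For $W$ as in Proposition 3.1, $S\otimes W$ has a nonzero periodic functional.*

*Proof.* Consider the subspaces $\mathcal F_+=\mathbb C[\cot\pi x]$ and $\mathcal F_-=(\sin\pi x)^{-1}\mathcal F_+$ of $\mathbb C((x))$. We claim that $f\in\mathcal F_\pm$ if and only if $\operatorname{Res}P_\pm f^{(k)}=0$ for all $k\ge0$.

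The condition is necessary because $\mathcal F_\pm$ is stable under $d/dx$ and $P_\pm\mathcal F_\pm$ consists of derivatives. Conversely, subtract an element of $\mathcal F_\pm$ to reduce to $f\in x\mathbb C[[x]]$ in the $+$ case and $f\in\mathbb C[[x]]$ in the $-$ case. A nonzero leading term $x^d$ would give a nonzero residue for $k=d-1$ or $k=d$ respectively. This proves the claim.

Since $Y(\partial a,x)=\frac d{dx}Y(a,x)$, a functional $\varphi$ is periodic if and only if $\varphi(Y(a,x)b)\in\mathcal F_{\varepsilon(a)}$ for all $a,b$. As $S$ is even and $\mathcal F_+\mathcal F_\pm\subset\mathcal F_\pm$, the tensor product of periodic functionals on $S$ and $W$ is periodic. It remains to construct one on $S$.

Identify $S$ with the polynomial ring in the $\partial^ky_i$. Put $h(x)=\pi\cot\pi x-x^{-1}$ and
$$\langle\partial^ky_i,\partial^ly_j\rangle=(-1)^l\,\Pi_{ij}\,h^{(k+l)}(0).$$
This pairing is symmetric because $h$ is odd, and it is invariant under translating both arguments. Let $\varphi_S(\mathbf 1)=1$. On a monomial, let $\varphi_S$ be the sum, over perfect matchings of its factors, of the products of the pairings.

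By Wick's theorem, $\varphi_S(Y(a,x)b)$ is a sum over perfect matchings of the factors of the monomials $a$ and $b$. A pair within $a$ or within $b$ contributes a constant. A mixed pair contributes a multiple of a derivative of $x^{-1}+h(x)=\pi\cot\pi x$. So $\varphi_S$ is periodic. ∎

## 4. The completion at a symplectic point

Let $V$ be as in Theorem 2. View a symplectic point as a map $\lambda:V\to R_V\to\mathbb C$. Put $\mathfrak m=\ker\lambda$, with image $\bar{\mathfrak m}$ in $R_V$. For $p\in\frac12\mathbb Z$ let $G^p$ be the span of the monomials
$$a^1_{(-n_1-1)}\cdots a^k_{(-n_k-1)}\mathbf 1,\qquad k\geq 0,\quad a^i\in\mathfrak m,\quad n_i\ge0,\quad\sum_i(n_i+\tfrac12)\ge p.$$
Then $G^p=V$ for $p\le0$, $G^{1/2}=\mathfrak m$, and $C_2(V)\subset G^{3/2}$. For $p\ge0$ the image of $G^p$ in $R_V$ is $\bar{\mathfrak m}^{2p}$.

**Lemma 4.1.** $(G^p)_{(n)}G^{p'}\subset G^{p+p'-n-1}$ *for all $n\in\mathbb Z$.*

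*Proof.* We first show $a_{(n)}G^{p'}\subset G^{p'-n-1/2}$ for $a\in\mathfrak m$. For $n<0$ this is the definition. For $n\ge0$, induct on the length of a monomial $b_{(-k-1)}w$ with $w\in G^{p'-k-1/2}$, using
$$a_{(n)}b_{(-k-1)}w=\pm b_{(-k-1)}a_{(n)}w+\sum_{j\geq0}\binom nj(a_{(j)}b)_{(n-k-1-j)}w.$$
The first term is covered by induction. Write $a_{(j)}b$ as an element of $\mathfrak m$ plus a multiple of $\mathbf 1$. The former contributes to $G^{p'-n+j}$, by induction. The latter contributes only if $n=k+j$, and then it contributes to $G^{p'-n+j-1/2}$.

The general case follows by induction on the length of the first argument, from
$$(a_{(-k-1)}u)_{(n)}=\sum_{j\ge0}\binom{k+j}{j}\big(a_{(-k-1-j)}u_{(n+j)}\pm u_{(n-k-1-j)}a_{(j)}\big).\qquad∎$$

So $\mathcal G=\bigoplus_p\mathcal G_p$, with $\mathcal G_p=G^p/G^{p+1/2}$, is a vertex superalgebra. It is strongly generated by the finite-dimensional space $\mathcal G_{1/2}=\bar{\mathfrak m}/\bar{\mathfrak m}^2$, and $\mathcal G_0=\mathbb C\mathbf 1$.

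Let $\hat V=\varprojlim V/G^p$, with its induced filtration $\hat G^p$. Every product extends continuously to $\hat V$. The Borcherds identity holds in $\hat V$ with convergent sums, because its $j$-th terms lie in $\hat G^{j-\mathrm{const}}$ uniformly in the arguments.

**Theorem 4.2.** *There are a $\beta\gamma$-system $S$, an algebra $W$ as in Proposition 3.1, and an isomorphism of topological superspaces*
$$\hat V\cong\prod_r(S\otimes W)_r$$
*preserving all products.*

*Proof.* **Step 1: Darboux coordinates.** Choose even $x_1,\dots,x_m\in\mathfrak m$ that give local coordinates on $X_V$ at $\lambda$. The antisymmetric matrix $\Pi_{ij}=\lambda(x_{i(0)}x_j)$ is invertible. Suppose even vectors $y_i\equiv x_i\bmod G^1$ satisfy
$$y_{i(n)}y_j-\delta_{n0}\Pi_{ij}\mathbf 1\in G^{p-n}\quad\text{for all }n\ge0.\tag{4.1}$$
For $p=\frac12$ we can take $y_i=x_i$. We show how to increase $p$ by $\frac12$.

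Work in $\mathcal G$, and write $[a\,{}_z\,b]=\sum_{n\ge0}z^na_{(n)}b/n!$. Let $\phi_{ij}(z)\in\mathcal G[z]$ have as its coefficient of $z^n/n!$ the class of (4.1) in $\mathcal G_{p-n}$. Skew-symmetry and the Jacobi identity give
$$\phi_{ij}(z)=-\phi_{ji}(-z-\partial),\qquad[x_i\,{}_z\,\phi_{jk}(w)]=[x_j\,{}_w\,\phi_{ik}(z)]+[\phi_{ij}(z)\,{}_{z+w}\,x_k].$$

Let $\xi_i$ be the linear combinations of the $x_j$ with $x_{i(0)}\xi_j=\delta_{ij}\mathbf 1$ in $\mathcal G$. Define $\iota_i:\mathcal G[z]\to\mathcal G$ by $z^nf\mapsto n!\,\xi_{i(-n-1)}f$. Then
$$\partial\,\iota_i=\iota_i\,(z+\partial),\qquad[x_j\,{}_w\,\iota_if(z)]=\delta_{ij}f(w)+\iota_i[x_j\,{}_w\,f(z)].$$
Put $u_k=\sum_i\iota_i\phi_{ik}(z)\in\mathcal G_{p+1/2}$. These rules and skew-symmetry give
$$[x_j\,{}_w\,u_k]=\phi_{jk}(w)+\sum_i\iota_i[x_j\,{}_w\,\phi_{ik}(z)],$$
$$[u_j\,{}_w\,x_k]=\phi_{jk}(w)+\sum_i\iota_i[\phi_{ij}(z)\,{}_{z+w}\,x_k].$$
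By the Jacobi identity their sum is $(2+\mathcal N)\phi_{jk}(w)$, where $\mathcal N=\sum_{i}\sum_{n\ge0}\xi_{i(-n-1)}x_{i(n)}$.

The modes of the $x_i$ form a Weyl algebra. Since its grading is bounded below, $\mathcal G$ is a direct sum of Fock modules, and $\mathcal N$ is the number operator. Thus $\mathcal N$ is diagonalizable with nonnegative integer eigenvalues. It commutes with $\partial$, and $x_{i(n)}$ lowers its eigenvalues by one for $n\ge0$. Hence $u_k'=(1+\mathcal N)^{-1}u_k$ satisfies
$$[x_j\,{}_w\,u'_k]+[u'_j\,{}_w\,x_k]=\phi_{jk}(w).$$

Subtract from each $y_k$ an even lift of $u_k'$ to $G^{p+1/2}$. The quadratic error lies in $G^{2p-n}\subset G^{p+1/2-n}$, so (4.1) now holds for $p+\frac12$. In the limit we obtain $y_i\in\hat V$ with $y_i\equiv x_i\bmod\hat G^1$ and
$$y_{i(n)}y_j=\delta_{n0}\Pi_{ij}\mathbf 1\qquad(n\ge0).$$
They generate a $\beta\gamma$-system $S$.

**Step 2: splitting off $S$.** Let $\hat W$ be the common kernel of the $y_{i(n)}$, $n\ge0$. It is a closed subalgebra containing $\mathbf 1$. Let $\eta_i$ be the linear combinations of the $y_j$ with $y_{i(0)}\eta_j=\delta_{ij}\mathbf 1$.

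For a multi-index $\alpha$, let $\eta^\alpha$ be the corresponding monomial in the $\eta_{i(-n-1)}$, and $y^\alpha$ the monomial in the $y_{i(n)}$, where $n\geq0$. The operators $\eta^\alpha$ tend to zero uniformly, so
$$\operatorname{pr}=\sum_\alpha\frac{(-1)^{|\alpha|}}{\alpha!}\,\eta^\alpha y^\alpha$$
converges. By the Weyl relations it is a continuous projection onto $\hat W$, and every $v\in\hat V$ has the unique Taylor expansion $v=\sum_\alpha\eta^\alpha\operatorname{pr}(y^\alpha v)/\alpha!$ with coefficients in $\hat W$. Thus
$$\hat V=\prod_pS_p\otimes\hat W,$$
and $\operatorname{pr}$ is the projection to the factor $p=0$.

The modes of $S$ commute with those of $\hat W$. The iterate formula, by induction on the length of $s$, therefore gives the convergent expansion
$$(s\otimes w)_{(n)}(s'\otimes w')=\sum_{k+l=n-1}s_{(k)}s'\otimes w_{(l)}w'.\tag{4.2}$$
We draw two consequences.

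First, let $\omega$ be the conformal vector of $V$ and put $\tau=\operatorname{pr}(\omega)$. For $w\in\hat W$, applying $\operatorname{pr}$ to $\partial w=\omega_{(0)}w$ gives $\partial w=\tau_{(0)}w$. By the commutator formula, $D=\tau_{(1)}$ then satisfies
$$D(a_{(n)}b)=(Da)_{(n)}b+a_{(n)}Db-(n+1)a_{(n)}b\qquad(a,b\in\hat W).\tag{4.3}$$

Second, let $F^1$ be the closure of $C_2(\hat W)$. In (4.2), $s_{(k)}s'$ has a vacuum component only if $k\ge-1$. Hence $\operatorname{pr}$ maps $C_2(\hat V)$ into $F^1$. It also kills $y_{i(-1)}\hat V$. So $\hat W/F^1$ is a quotient of $\hat R/(y_1,\dots,y_m)$, where $\hat R$ is the $\bar{\mathfrak m}$-adic completion of $R_V$. The nilradical $\mathfrak n$ of $R_V$ is finitely generated and nilpotent, and $\hat R/\mathfrak n\hat R=\mathbb C[[y_1,\dots,y_m]]$. Therefore
$$\dim\hat W/F^1<\infty.$$

**Step 3: grading $\hat W$.** Let $F^p$ be the closed span of the monomials $a^1_{(-n_1-1)}\cdots a^k_{(-n_k-1)}\mathbf 1$ with $a^i\in\hat W$, $n_i\geq0$ and $\sum n_i\ge p$. This is Li's filtration [Li], and its first term is the $F^1$ above. The induction of Lemma 4.1 gives
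$$(F^p)_{(n)}F^{p'}\subset F^{p+p'-n-1},\qquad (F^p)_{(n)}F^{p'}\subset F^{p+p'-n}\ \text{ if }n\ge0.$$
As in [Li], it follows that $\operatorname{gr}_F\hat W$ is a supercommutative associative algebra under the $(-1)$-product, with derivation $\partial$. By (4.3), $D$ preserves each $F^p$ and induces a derivation with $[D,\partial]=\partial$.

Choose a basis $\{e_j\}$ of $\hat W/F^1$ consisting of generalized $D$-eigenvectors of definite parity, with eigenvalues $\alpha_j$. The finitely many products
$$e_{j_0}\,(\partial^{n_1}e_{j_1})\cdots(\partial^{n_k}e_{j_k}),\qquad n_i\ge1,\quad\sum n_i=p,\tag{4.4}$$
span a dense subspace of the Hausdorff space $F^p/F^{p+1}$, hence all of it. So $F^p$ is closed of finite codimension, and therefore open. Since $F^p\subset\hat G^p$, we get $\hat W=\varprojlim\hat W/F^p$.

We next bound the length $k$ of a nonzero product (4.4). Each $e_j$ is a scalar plus a nilpotent element. In characteristic zero, derivatives of nilpotent elements are nilpotent, so $\partial^ne_j$ is nilpotent for $n\ge1$. For any $K$, the number of factors in a nonzero product with $n_i<K$ is thus bounded independently of $p$. There are at most $p/K$ factors with $n_i\geq K$. Hence $k=o(p)$ as $p\to\infty$.

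Choose a $\mathbb Q$-linear map $\rho:\mathbb C\to\mathbb Q$ with $\rho(1)=1$, and an even $M$ with all $\rho(\alpha_j)\in\frac1M\mathbb Z$. The product (4.4) has generalized eigenvalue $p+\sum_i\alpha_{j_i}$. So every eigenvalue $\alpha$ of $D$ on $F^p/F^{p+1}$ satisfies
$$\rho(\alpha)\in\tfrac1M\mathbb Z,\qquad\rho(\alpha)=p+o(p).$$

Decompose each $\hat W/F^p$ into generalized eigenspaces, grouped by the value $r=\rho(\alpha)$. For fixed $r$ these pieces stabilize as $p\to\infty$. We obtain
$$\hat W=\prod_rW_r,$$
with $W_r$ finite-dimensional and zero for $r\ll0$.

By (4.3), $W=\bigoplus_rW_r$ is a graded vertex superalgebra. It is $C_2$-cofinite because $F^1=\prod_rC_2(W)_r$. The degree-two component $\tau'$ of $\tau$ satisfies $\tau'_{(0)}=\partial$. Together with (4.2), this proves the theorem. ∎

## 5. Proof of Theorem 2

Let $\lambda$ be symplectic. Identify $\hat V$ with $\prod_r(S\otimes W)_r$ by Theorem 4.2, and write $v_r$ for the components of the image of $v\in V$. By Proposition 3.2, there is a nonzero periodic functional $\varphi$ on $S\otimes W$. Put
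$$\Phi(v)=\sum_r\varphi(v_r)\,t^r\in\mathbb C((t^{1/M})).$$

Let $a,b\in V$ be $L(0)$-eigenvectors, and write $P_{\varepsilon(a)}(x)=\sum_kc_kx^k$. Since $(a_r)_{(k)}b_s$ has degree $r+s-k-1$,
$$\sum_kc_k\,t^{k+1}\,\Phi(a_{(k)}b)=\sum_{r,s}t^{r+s}\varphi(a_r\circ b_s)=0.$$
Only finitely many terms contribute to each power of $t$. Also $a_{(k)}b$ has $L(0)$-weight $\operatorname{wt}a+\operatorname{wt}b-k-1$. So the linear map $\Psi$ defined by $\Psi(v)=t^{-n}\Phi(v)$ for $v\in V_n$ vanishes on $O(V)$.

Let $e$ be the least degree on which $\varphi$ is nonzero, and put $\psi(v)=\varphi(v_e)$. This functional is nonzero on $V$, because the image of $V$ is dense in $\hat V$. By continuity it vanishes on $G^p$ for some $p>0$.

Suppose $u\in O(V)$ has top-weight component $u'\in V_n$. The coefficient of $t^{e-n}$ in $\Psi(u)=0$ is $\psi(u')$. By Lemma 2.1, $\psi(I)=0$. Consequently
$$I/C_2(V)+\bar{\mathfrak m}^{2p}\ne R_V.$$
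This forces the ideal $I/C_2(V)$ to lie in $\bar{\mathfrak m}$. That is, $\lambda\in\operatorname{Specm}\operatorname{gr}A_g(V)$.

If $V$ is quasi-lisse, each irreducible component of $X_V$ has a dense open leaf, so the symplectic points are dense. The closed subset $\operatorname{Specm}\operatorname{gr}A_g(V)$ is then all of $X_V$. If $A_g(V)$ is finite-dimensional, $X_V$ is finite, so the finitely generated algebra $R_V$ is finite-dimensional. The converse holds because $R_V$ surjects onto $\operatorname{gr}A_g(V)$. ∎

## 6. The even part

The next statement is the super analogue of the order-two case of Miyamoto's theorem [Mi2]. We include a direct proof.

**Proposition 6.1.** *If $V$ is a simple $C_2$-cofinite VOSA of strong CFT type, then $U=V_{\bar0}$ is simple and $C_2$-cofinite.*

*Proof.* Assume $V_{\bar1}\ne0$. For nonzero $w$ of definite parity, the vectors $v_{(k)}w$ span $V$ [LL, Proposition 4.5.6]. Hence $U$ is simple. It also follows that there are odd homogeneous $c,c'$ and an integer $k_0$ with $c_{(k_0)}c'=\mathbf 1$.

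Let $\Gamma$ be a finite set of homogeneous vectors of positive weight whose images generate $R_V$. The associated graded algebra of Li's filtration on $V$ is generated by the nilpotent elements $\partial^na$, $a\in\Gamma$, and the filtration is finite on each $V_n$. Therefore, for every $K\geq1$,
$$\sum_{a\in\Gamma,\ k>K}a_{(-k)}V\quad\text{has finite codimension in }V.\tag{6.1}$$

Let $f\ne0$ be a functional on $V$ that is supported on $U_n$ and vanishes on $C_2(U)$. We must bound $n$ independently of $f$. We have
$$f(Y(u,x)w)\in\mathbb C[x^{-1}]\qquad(u\in U,\ w\in V).\tag{6.2}$$
If no positive power of $x$ occurs in any $f(Y(a,x)w)$ with $a\in\Gamma$ and $w\in V$, then (6.1) bounds $n$. Otherwise let $d>0$ be the largest exponent that occurs, and let it occur for $a\in\Gamma$. By (6.2), $a$ is odd. Put $f'=f\circ a_{(-d-1)}\ne0$.

**Step 1: $f'$ is supported in bounded weight.** Let $N$ be a locality order for all pairs in $\Gamma$. For $b\in\Gamma$ and homogeneous $w$, put
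$$P(x,y)=(x-y)^Nf(Y(a,x)Y(b,y)w).$$
By locality, $P$ is a homogeneous Laurent polynomial of degree at most $d+N$ in each variable. Its coefficient of $x^{d+N}$ is $f'(Y(b,y)w)$. If $b$ is even, (6.2) shows that this coefficient has degree at most $N$ in $y$.

Suppose $b$ is odd and $P\ne0$ has total degree $h>0$. By associativity,
$$P(y+z,y)=z^Nf\big(Y(Y(a,z)b,y)w\big).$$
The coefficient of $z^j$ is a multiple of $y^{h-j}$, so it vanishes for $j<h$ by (6.2). Thus $(x-y)^h$ divides $P$. The exponents of $x$ in $P$ lie in $[h-d-N,\,d+N]$, so $h\le2(d+N)-h$. Hence $h\le d+N$, an inequality that is trivial when $h\le0$. So $f'(Y(b,y)w)$ has degree at most $0$ in $y$.

In both cases $f'$ kills $b_{(-k)}V$ for $k>N+1$. By (6.1), there is an odd homogeneous $b\in V$, of weight bounded independently of $f$, with $f(a_{(-d-1)}b)\ne0$.

**Step 2: a four-point function.** Put $(a^1,a^2,a^3,a^4)=(a,b,c,c')$. These vectors have bounded weights, so they have a common locality order $N'$ independent of $f$. Consider
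$$Q=\prod_{i<j}(x_i-x_j)^{N'}\,f\big(Y(a^1,x_1)\cdots Y(a^4,x_4)\mathbf 1\big).$$
This is a homogeneous polynomial of degree $n+6N'-\sum_i\operatorname{wt}a^i$. It is nonzero because $f(a_{(-d-1)}b_{(-1)}c_{(k_0)}c')\ne0$.

The coefficients of $Y(a^1,z)a^2$ are even. By associativity and (6.2), $Q(y+z,y,x_3,x_4)$ has degree at most $4N'$ in $y$. By locality the same argument applies to every pair, so
$$(\partial_{x_i}+\partial_{x_j})^{4N'+1}Q=0\qquad(i\ne j).$$
Four of the operators $\partial_{x_i}+\partial_{x_j}$ form a basis of the constant vector fields on $\mathbb C^4$. Hence $\deg Q\le16N'$, which bounds $n$. ∎

## 7. Proof of Theorem 1

We use the following results.

1. If $V$ is $g$-rational, then $A_g(V)$ is finite-dimensional [DZ].
2. If $V$ is simple and $V_{\bar0}$ is rational, then $V$ is rational and $\sigma$-rational [DH1, Proposition 3.6; DH2, Theorem 4.1].
3. Let $U$ be a simple, self-contragredient, $C_2$-cofinite vertex operator algebra of CFT type. Its grading-restricted generalized modules form a modular, not necessarily semisimple, finite tensor category $\operatorname{Rep}U$, with twist $\theta=e^{2\pi iL(0)}$ [Mc3, Theorem 4.5]. Every finitely generated weak $U$-module belongs to $\operatorname{Rep}U$ [ABD, Mi1].
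4. If such a $U$ is the even part of a VOSA $V$, then $V$ is an associative superalgebra in $\operatorname{Rep}U$. The induced module $V\otimes X$ is an untwisted $V$-module if the double braiding of $V_{\bar1}$ with $X$ is $1$, and a $\sigma$-twisted $V$-module if it is $-1$ [CKM, Mc1].
5. Let $\mathcal C$ be a modular finite tensor category with unit $\mathbb 1$ and braiding $c$. Let $\mathcal L$ be the coend of $X^*\otimes X$, with structure maps $i_X$. Then the pairing $\Omega:\mathcal L\otimes\mathcal L\to\mathbb 1$ defined by
$$\Omega\,(i_X\otimes i_Y)=(\mathrm{ev}_X\otimes\mathrm{ev}_Y)(\mathrm{id}\otimes c_{Y^*,X}c_{X,Y^*}\otimes\mathrm{id})$$
induces an isomorphism $\mathcal L\cong\mathcal L^*$ [Sh].

If $J\in\mathcal C$ satisfies $J\otimes J\cong\mathbb 1$, then the double braiding with $J$ has square $1$. Its two eigenvalues give a decomposition $\mathcal C=\mathcal C_+\oplus\mathcal C_-$ of abelian categories, and both summands are closed under duals.

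**Lemma 7.1.** *Let $\mathcal C$ be a modular finite tensor category, and let $J\otimes J\cong\mathbb 1$ with $\theta_J=-1$. If $\mathcal C_+$ or $\mathcal C_-$ is semisimple, then $\mathcal C$ is semisimple.*

*Proof.* Projective objects form a tensor ideal closed under duals, so it suffices to show that $\mathbb 1$ is projective. This is clear if $\mathcal C_+$ is semisimple.

Suppose $\mathcal C_-$ is semisimple. The coend splits as $\mathcal L=\mathcal L_+\oplus\mathcal L_-$, where $\mathcal L_-=\bigoplus X^*\otimes X$ is summed over the simple objects of $\mathcal C_-$. These objects $X$ are projective, so $\mathcal L_-^*$ is projective. Put
$$\chi=i_{\mathbb 1}\,\mathrm{ev}_{\mathbb 1}^{-1}-i_J\,\mathrm{ev}_J^{-1}:\ \mathbb 1\to\mathcal L.$$
For $Y\in\mathcal C_+$ we have $\Omega(\chi\otimes i_Y)=\mathrm{ev}_Y-\mathrm{ev}_Y=0$. Under the isomorphism $\mathcal L\cong\mathcal L^*$, the map $\chi$ therefore factors through $\mathcal L_-^*$.

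Define $\zeta:\mathcal L\to\mathbb 1$ by $\zeta\,i_X=\mathrm{ev}_X(\mathrm{id}\otimes\theta_X)$. Then $\zeta\chi=1-\theta_J=2$. So $\mathbb 1$ is a direct summand of a projective object. ∎

*Proof of Theorem 1.* By result 2, (c) implies (a) and (b).

Conversely, suppose that $V$ is $g$-rational for one $g\in\{1,\sigma\}$. By result 1 and Theorem 2, $V$ is $C_2$-cofinite. If $V_{\bar1}=0$ there is nothing more to prove, so assume $J=V_{\bar1}\ne0$.

By Proposition 6.1, $U=V_{\bar0}$ is simple and $C_2$-cofinite. It is self-contragredient because $L(1)U_1=0$. So result 3 applies to $\mathcal C=\operatorname{Rep}U$. The weights of $J$ lie in $\frac12+\mathbb Z$, so $\theta_J=-1$.

The product $\mu:J\otimes J\to U$ is nonzero, hence surjective. Associativity gives $\mu\otimes\mathrm{id}_J=\mathrm{id}_J\otimes\mu$, and therefore $\mu\otimes\mathrm{id}_{J\otimes J}=\mathrm{id}_{J\otimes J}\otimes\mu$. On $\ker\mu\otimes J\otimes J$ the left side is zero, while the right side has image $\ker\mu$. Thus $J\otimes J\cong U$.

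Take the sign $+$ if $g=1$ and $-$ if $g=\sigma$. Let $X'\subset X$ be objects of $\mathcal C_\pm$. By result 4, $V\otimes X'\subset V\otimes X$ are $g$-twisted $V$-modules. They are admissible, with grading given by the generalized eigenspaces of $L(0)$. By $g$-rationality there is a retraction $V\otimes X\to V\otimes X'$. The composite
$$X\hookrightarrow V\otimes X\to V\otimes X'=X'\oplus(J\otimes X')\to X'$$
is a $U$-linear retraction. Hence $\mathcal C_\pm$ is semisimple, and so is $\mathcal C$ by Lemma 7.1.

Every weak $U$-module is the sum of its finitely generated submodules, which lie in $\mathcal C$. It is therefore completely reducible. This proves (c). ∎
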